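# The quasi-isometry classes of surface-by-free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify surface-by-(noncyclic) free groups up to quasi-isometry, with no assumption on the monodromy. If the monodromy group is infinite, every finitely generated group quasi-isometric to such a group $\Gamma$ is virtually surface-by-free. Quasi-isometry to $\Gamma$ forces commensurability with $\Gamma$ exactly when the monodromy group has full support. Farb and Mosher proved classification and rigidity for word hyperbolic $\Gamma$, and later extensions required the monodromy to be faithful and irreducible. The proofs combine cross-ratios on the circle, pseudo-Anosov rigidity on subsurfaces, and a common covering argument.

## 1. Introduction

Let $S$ be a closed oriented surface of genus at least 2, and let $F$ be a free group of finite rank at least 2. A homomorphism $\rho\colon F\to\mathrm{Out}(\pi_1S)$ determines an extension
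$$1\to\pi_1S\to\Gamma\to F\to1 .$$
We call $\Gamma$ a *surface-by-free group*, $\rho$ its *monodromy*, and $H=\rho(F)$ its *monodromy group*. The monodromy is *faithful* if $\rho$ is injective. After passing to finite index, $H$ lies in the mapping class group $\mathrm{Mod}(S)$.

Farb and Mosher [FM02] treated the word hyperbolic case, in which $\rho$ is faithful and $H$ is a Schottky group. They proved that the quasi-isometry group $\mathrm{QI}(\Gamma)$ equals the abstract commensurator and contains $\Gamma$ with finite index. From this they deduced a classification theorem and a rigidity theorem. Mosher [Mo03] computed the fiber respecting quasi-isometries of the extension by any infinite irreducible subgroup of $\mathrm{Mod}(S)$. Margolis [Ma21] used this to prove rigidity for irreducible subgroups of type $F_3$ with infinitely many ends. Lattice Veech groups were treated by different methods in [DDLS24].

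Among surface-by-free groups, these results cover faithful irreducible monodromy. In every other case $\mathrm{QI}(\Gamma)$ is uncountable (Proposition 8.1), so it cannot be the commensurator. We show that classification and rigidity can nevertheless be settled for all monodromies.

### Statement of results

A subgroup $H\le\mathrm{Mod}(S)$ has a canonical reduction system $\mathcal C$, recalled in §2.3. The curves of $\mathcal C$ cut $S$ into *pieces*. On each piece, a suitable finite index subgroup of $H$ either contains a pseudo-Anosov class or acts trivially. We call the piece *active* or *inert* accordingly.

The *support* of $H$ is the union $A\subset S$ of the active pieces and of annuli about the curves of $\mathcal C$. We say that $H$ has *full support* if $A=S$. Infinite irreducible groups have full support, and so do many reducible ones.

**Definition.** A *loose cover* of $(S,H)$ consists of a closed connected oriented surface $\hat S$, a compact subsurface $\hat A\subset\hat S$, and a finite orientation preserving covering map $q\colon\hat A\to A$. We require that each complementary component $\hat Z$ of $\hat A$ have negative Euler characteristic and satisfy $q(\partial\hat Z)=\partial Z$ for some inert piece $Z$.

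The degree of $q$ may vary between components of $A$. A finite index subgroup of $H$ lifts to $\hat A$ and extends by the identity to a subgroup $\hat H\le\mathrm{Mod}(\hat S)$.

Subgroups $H_i\le\mathrm{Mod}(S_i)$, $i=1,2$, are *loosely commensurable* if, for some orientation of $S_2$, they have loose covers with the same pair $(\hat S,\hat A)$ such that $\hat H_1\cap\hat H_2$ has finite index in both lifts. For groups of full support, a loose cover is an ordinary finite cover.

**Theorem 1.1 (Classification Theorem).** *Two surface-by-free groups are quasi-isometric if and only if*

1. *their monodromies are both faithful or both unfaithful, and*
2. *their monodromy groups are loosely commensurable.*

*If one monodromy group has full support, this happens if and only if the two groups are abstractly commensurable.*

For example, all surface-by-free groups whose monodromy group is generated by a single positive multitwist are quasi-isometric. None of them is quasi-isometric to one whose monodromy group is generated by a multitwist with both signs.

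**Theorem 1.2 (Quasi-isometric rigidity).** *Let $\Gamma$ be a surface-by-free group with monodromy group $H$.*

1. *If $H$ is infinite, every finitely generated group quasi-isometric to $\Gamma$ has a surface-by-free subgroup of finite index.*
2. *Every finitely generated group quasi-isometric to $\Gamma$ is abstractly commensurable with $\Gamma$ if and only if $H$ has full support.*

**Remark.** The hypothesis in (1) is necessary. If $H$ is finite, $\Gamma$ is virtually $\pi_1S\times F$. It is then quasi-isometric to irreducible cocompact lattices in $\mathrm{PSL}_2(\mathbb R)\times\mathrm{PGL}_2(\mathbb Q_p)$. By Margulis's normal subgroup theorem, these are not virtually surface-by-free.

The main step does not involve free groups. For $H\le\mathrm{Mod}(S)$, write $\Gamma_H$ for the preimage of $H$ in $\mathrm{Aut}(\pi_1S)$.

**Theorem 1.3 (Fiber respecting classification).** *Let $H_i\le\mathrm{Mod}(S_i)$, $i=1,2$, be any finitely generated subgroups. There is a fiber respecting quasi-isometry $\Gamma_{H_1}\to\Gamma_{H_2}$ if and only if $H_1$ and $H_2$ are loosely commensurable.*

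### Outline of the proofs

In §2 we replace a quasi-isometry by a homeomorphism of the circle, called a coarse conjugacy. This viewpoint comes from [FM02], [Mo03] and Whyte [Wh10]. Whyte also found the faithful/unfaithful dichotomy, for the groups $\mathbb Z^n\rtimes F$.

In §3 we build a coarse conjugacy from a loose cover. For the converse, §4 shows that a coarse conjugacy respects the reduction system and is linear on twisting. In §5 we show that it is a commensuration on each active piece. These local commensurations need not fit together into a global one, and in §6 we rearrange them into a common loose cover. The theorems are proved in §7.

The division into flexible and rigid pieces is modeled on the work of Behrstock and Neumann on 3-manifold groups [BN08], [BN12]. The count in §6 is in the spirit of Leighton's theorem [Le82] and its use in [Wo21], [SW22].

## 2. Preliminaries

### 2.1 Uniform families

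Let $N$ be the fundamental group of a compact hyperbolic surface with geodesic, possibly empty, boundary. Let $\Omega\subset S^1$ be its limit set. The group $N$ acts properly and cocompactly on triples of distinct points of $\Omega$, and $\mathrm{Aut}(N)$ acts faithfully on $\Omega$.

Given a second such pair $(N',\Omega')$, a family of homeomorphisms $\Omega\to\Omega'$ is *uniform* if its members extend to quasi-isometries of the convex hulls with common constants. Write $[a,b;x,y]$ for the distance between the orthogonal projections of $x$ and $y$ to the geodesic $ab$. The following facts are standard; see [Pa96].

- **(U1)** Uniformity is preserved by inverses, by products of families, by composition with elements of $N$ and $N'$, and by restriction to smaller limit sets.
- **(U2)** For a uniform family there is $K$ with $[fa,fb;fx,fy]\le K[a,b;x,y]+K$ for all its members $f$.
- **(U3)** A uniform family that carries one triple into a compact set of triples is precompact. Thus any uniform family becomes precompact when its members are composed with suitable elements of $N'$. We call this *normalizing* the family.

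We also use the following consequence.

- **(U4)** Let $\Delta,\Delta'$ be groups of homeomorphisms of $\Omega,\Omega'$ containing $N,N'$ with finite index. A uniform family whose members conjugate $\Delta$ onto $\Delta'$ lies in finitely many cosets $N'f$.

Indeed, after normalizing, the conjugates of a finite generating set of $\Delta$ lie in a precompact, hence finite, subset of $\Delta'$. Each $f$ is determined by the isomorphism it induces. In particular, a set of mapping classes whose lifts form a uniform family is finite.

### 2.2 Fiber respecting quasi-isometries

Consider finitely generated extensions $1\to N_i\to\Gamma_i\to Q_i\to1$, with $N_i$ as above. The group $\Gamma_i$ acts on $\Omega_i$ through $\mathrm{Aut}(N_i)$.

A quasi-isometry $\Phi\colon\Gamma_1\to\Gamma_2$ is *fiber respecting* if it carries each coset of $N_1$ to within uniformly bounded Hausdorff distance of a coset of $N_2$. It then induces a quasi-isometry $\phi\colon Q_1\to Q_2$. Its restriction to $N_1$ induces a homeomorphism $f\colon\Omega_1\to\Omega_2$.

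**Lemma 2.1.** *A homeomorphism $f$ and a quasi-isometry $\phi$ are induced by a fiber respecting quasi-isometry if and only if the family*
$$\{\gamma_2^{-1}f\gamma_1 : \gamma_2N_2=\phi(\gamma_1N_1)\}$$
*is uniform. The constants of the family depend only on the constants of the quasi-isometry and on its Hausdorff bound.*

*Proof.* Given $\Phi$, the maps $n\mapsto\gamma_2^{-1}\Phi(\gamma_1n)$ are uniformly close to quasi-isometries $N_1\to N_2$ with common constants. Their boundary maps are $\gamma_2^{-1}f\gamma_1$.

Conversely, choose $\Phi(\gamma)$ in the coset $\phi(\gamma N_1)$ so that the maps $k_\gamma=\Phi(\gamma)^{-1}f\gamma$ form a precompact family. Let $s$ be a generator of $\Gamma_1$. The element $\Phi(\gamma)^{-1}\Phi(\gamma s)$ has bounded image in $Q_2$ and acts on $\Omega_2$ as $k_\gamma sk_{\gamma s}^{-1}$. Since $N_2$ acts properly on triples, there are only finitely many such elements. So $\Phi$ is coarsely Lipschitz. The same construction for $f^{-1}$ gives a map which, by the same finiteness, is a coarse inverse of $\Phi$. $\square$

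**Theorem 2.2** ([FM00, Theorem 7.7]; see [FM02, Lemma 4.3]). *Every quasi-isometry between surface-by-free groups is fiber respecting. The Hausdorff bound depends only on the groups and the quasi-isometry constants.*

For $h\in\mathrm{Mod}(S)$, let $\tilde h$ denote any lift of $h$ to the circle.

**Definition.** A homeomorphism $f$ of $S^1$ is a *coarse conjugacy* from $H_1\le\mathrm{Mod}(S_1)$ to $H_2\le\mathrm{Mod}(S_2)$ if there is a relation $\mathcal R\subset H_1\times H_2$, containing $(1,1)$ and projecting onto both factors, such that
$$\{\tilde h_2^{-1}f\tilde h_1 : (h_1,h_2)\in\mathcal R\}$$
is uniform.

Multiplying the $h_i$ on the right by elements of a finite set preserves uniformity. So the notion is insensitive to finite index subgroups. By Lemma 2.1, a fiber respecting quasi-isometry induces a coarse conjugacy between the monodromy groups.

### 2.3 Pieces, tiles and twisting

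We always pass to finite index so that $H$ acts trivially on $H_1(S;\mathbb Z/3)$. By Ivanov [Iv92], $H$ is then torsion free and there is a multicurve $\mathcal C$ with two properties:

- $H$ preserves each curve of $\mathcal C$ and each of its sides;
- on each complementary piece, the image of $H$ is trivial or contains a pseudo-Anosov class.

We take $\mathcal C$ with the fewest curves. It is unique, as the proof of Proposition 4.1 also shows. A curve of $\mathcal C$ is *free* if it has inert pieces on both sides.

Put $N=\pi_1S$. The geodesic lifts of $\mathcal C$ to $\mathbb H^2$ are called *edges*. They cut $\mathbb H^2$ into closed *tiles*, each active or inert. A tile $P$ has stabilizer $N_P\le N$ and limit set $\partial P$. An oriented edge *faces* the tile on its left, and an oriented curve faces the piece on its left. A bar denotes reversal of orientation.

Let $e$ be an oriented edge over $c\in\mathcal C$, and let $n_e$ be the positive generator of its stabilizer. Orthogonal projection to $e$ gives coordinates on the left and right arcs of $S^1-\partial e$. We scale them so that $n_e$ acts by $x\mapsto x+1$.

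A mapping class $h$ preserving the oriented curve $c$ has a lift commuting with $n_e$. On the two arcs, this lift is within distance 1 of the translations by its translation numbers $\theta_l$ and $\theta_r$. Define the *twisting*
$$\tau_c(h)=\theta_r-\theta_l .$$
It is a homogeneous quasimorphism, independent of the lift and of the orientation of $e$. Lifting $h$ to a curve that covers $c$ with degree $d$ divides the twisting by $d$. If $c$ is free, then $\tau_c\colon H\to\mathbb Z$ is a homomorphism, and it is nonzero by minimality of $\mathcal C$.

**Lemma 2.3.** *Consider a set of mapping classes supported in $A$ and preserving each oriented curve of $\mathcal C$. If its image on each active piece is finite and each $\tau_c$ is bounded on it, then it is finite.*

*Proof.* Two such classes with the same restrictions to the active pieces differ by a multitwist about $\mathcal C$. A twist about $c$ changes $\tau_c$ by $\pm1$ and does not change the other twistings. $\square$

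## 3. Loose covers give coarse conjugacies

### 3.1 Flexibility of inert tiles

The next lemma is a version of [BN08, Theorem 1.3] with control on every boundary line. Control of this kind also appears in [CM17].

**Lemma 3.1.** *Let $P,P'$ be the universal covers of compact oriented hyperbolic surfaces with nonempty geodesic boundary. Color the boundary components of both surfaces by one finite set, using every color on each, and lift the colors to the boundary lines. There is $K$ with the following property.*

*For any orientation preserving isometry $\iota$ between boundary lines of the same color, there is an orientation and color preserving $K$-bilipschitz homeomorphism $P\to P'$ which is within $K$ of $\iota$ on the given line and within $K$ of an isometry on every boundary line.*

*Proof.* Decompose both surfaces into right-angled hexagons. Choose $r$ so large that the following hold in $P$ and in $P'$.

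- (a) Sides of hexagons, and orthogonal projections of one boundary line to another, have length at most $r$.
- (b) For each color, every segment of length $r$ in a boundary line $\ell$ contains the projection of another line of that color, at distance at most $r$ from $\ell$.

Condition (b) can be arranged because $\ell$ is periodic. A *bridge* is the common perpendicular of two boundary lines at distance at most $10r$. There are finitely many orbits of bridges.

We build the map one polygon at a time. Suppose that the part already built ends at a bridge $\alpha$, which is mapped to a bridge $\alpha'$. The region beyond $\alpha$ begins with two boundary rays $R_1,R_2$, and the region beyond $\alpha'$ with rays $R_1',R_2'$. We maintain the following condition:

> For $j=1,2$, an isometry $\iota_j$ between the lines containing $R_j$ and $R_j'$ has been assigned, and it takes the initial point of $R_j$ to within $2r$ of that of $R_j'$.

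To start, use (b) to choose bridges from the two given lines to lines of a common color, with feet in segments of length $r$ that correspond under $\iota$. We then work outward on both sides of these bridges.

By going around a finite connected union of hexagons containing $\alpha$, we find a nonempty sequence of lines beyond $\alpha$ that leads from $R_1$ to $R_2$ in steps of length at most $r$. Let $w$ be the word formed by their colors, and define $w'$ likewise in $P'$. Making these choices equivariantly, we have only finitely many configurations.

Fix a color $*$ and a large integer $n$. Let $z_j\in R_j$ be at distance $3rn/2$ from $\alpha$, and put $z_j'=\iota_j(z_j)$. On each of the four rays, take the interval that starts just past the projections of the lines already chosen and ends at $z_j$ or $z_j'$. Cut these intervals of $R_1,R_2,R_1',R_2'$ into
$$n,\qquad n+|w'|,\qquad n+|w|,\qquad n$$
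equal segments, respectively. For $n$ large, depending only on $P$ and $P'$, each segment has length between $r$ and $2r$. Use (b) to add one line over each segment. Choose the colors so that both enlarged sequences spell $*^nww'*^n$.

Consecutive lines are now joined by bridges. Together with $\alpha$ and $\alpha'$, these cut off convex right-angled polygons with matching sides. Only finitely many shapes occur. So we can map one polygon to the other by a uniformly bilipschitz homeomorphism that is affine on each side.

The new bridges on $R_j$ and $R_j'$ have their feet in the last segments, so the condition persists for $\iota_j$. To each of the two rays of a new line, assign the isometry that matches initial points.

Distinct bridges of a polygon are a definite distance apart, so the polygons exhaust $P$ and $P'$. Each boundary line consists of a bounded segment and two rays, and on each ray the map is boundedly close to its assigned isometry. $\square$

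### 3.2 The coarse conjugacy

**Proposition 3.2.** *Let $\hat H$ be the lift of $H$ to a loose cover, and let $\hat h\in\hat H$ denote the lift of $h$. There is a homeomorphism $f$ of $S^1$ such that the family $\{\tilde h^{-1}f\tilde{\hat h}:\hat h\in\hat H\}$ is uniform.*

*Proof.* If $A$ is empty, then $H$ is finite and there is nothing to prove. Otherwise give $S$ a metric in which the complementary components of $A$ are hyperbolic with geodesic boundary. Pull it back to $\hat A$. Extend it over $\hat S$ by hyperbolic metrics with the required boundary lengths.

Call the components of the preimages of $\hat A$ and $A$ in the universal covers *blocks*. We construct a homeomorphism $\Psi$ between the universal covers, working outward along the tree of blocks and complementary regions. On each block, $\Psi$ will be an isometry onto a block, lifting $q$.

A lift of $q$ on one boundary line of a block extends uniquely over the block. To extend over a complementary region above $\hat Z$, color each component of $\partial\hat Z$ by its image in $\partial Z$ and apply Lemma 3.1. Every orientation preserving isometry between lines of the same color is boundedly close to a lift of $q$. So after interpolating in collars, the extension is a lift of $q$ on each boundary line, and is the prescribed lift on the first one. The resulting $\Psi$ is bilipschitz. Let $f$ be its boundary map.

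Represent $h$ and $\hat h$ by homeomorphisms supported in $A$ and $\hat A$, with $q\hat h=hq$. On each block, $\tilde h^{-1}\Psi\tilde{\hat h}$ is again a lift of $q$. On each complementary region, it is $\Psi$ composed with deck transformations. Hence these maps are uniformly bilipschitz. $\square$

## 4. Coarse conjugacies remember the reduction system

### 4.1 Stable geodesics

**Proposition 4.1 (Tiles respected).** *A coarse conjugacy carries edges to edges, active tiles to active tiles, and inert tiles to inert tiles.*

*Proof.* Call a geodesic $ab$ *stable* if
$$\sup_{h\in H}\,[\tilde ha,\tilde hb;\tilde hx,\tilde hy]<\infty$$
whenever $x,y$ lie in the same component of $S^1-\{a,b\}$. By (U2), coarse conjugacies preserve stability. We recover the tiles from the stable geodesics in three steps.

*Edges, and axes of elements of $N_P$ for inert $P$, are stable.* Such a geodesic is the axis of an element $n$ whose conjugacy class is fixed by $H$. Choose lifts $\tilde h$ commuting with $n$. If $y$ lies between $n^{-k}x$ and $n^kx$, then $\tilde hy$ lies between $n^{-k}\tilde hx$ and $n^k\tilde hx$. This gives the bound.

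*A stable geodesic misses the interior of every active tile.* Let $h\in H$ be pseudo-Anosov on the corresponding piece. A geodesic $ab$ meeting the interior of the tile crosses a leaf of one of the two lifted invariant laminations of $h$. Indeed, if it crosses no leaf of the first, it is asymptotic to a half-leaf of the first. That half-leaf crosses the second infinitely often at definite angles (see [CB88]).

Let $\mu$ be the transverse measure of the lamination crossed, viewed as a measure on geodesics. Choose $x,y$ on one side of $ab$, with an endpoint of the crossed leaf between them. Let $B$ be the set of geodesics from the arc $xy$ to the other side of $ab$. Then $\mu(B)>0$.

Every geodesic in $B$ passes uniformly close to the segment between the projections of $x$ and $y$. Since $N$ is cocompact and preserves $\mu$, we get $\mu(B)\le C([a,b;x,y]+1)$, with $C$ independent of the four points. But $h$ multiplies $\mu$ by a constant different from 1, so $\mu(\tilde h^kB)$ is unbounded for $k\in\mathbb Z$. Thus $ab$ is not stable.

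*A stable geodesic crosses no edge.* By the last step we need only consider an edge $e$ over a free curve $c$. In the upper half plane, let $\partial e=\{0,\infty\}$ and $n_e(z)=\kappa z$, and let $a<0<b$. Choose $h$ with $\tau_c(h)\ne0$ and a lift commuting with $n_e$. Put $a_k=\tilde h^ka$ and $b_k=\tilde h^kb$. After inverting $h$ if necessary, $b_k/|a_k|\to\infty$.

The points $a/\kappa$ and $b/\kappa$ lie on one side of $ab$. They are carried to $a_k/\kappa$ and $b_k/\kappa$, and
$$[a_k,b_k;a_k/\kappa,b_k/\kappa]=\log(b_k/|a_k|)+O(1)\to\infty .$$

It follows that every stable geodesic is an edge or lies in an inert tile $P$. A geodesic in $P$ other than an edge is crossed by an axis of $N_P$. So the edges are exactly the stable geodesics crossed by no stable geodesic. The inert tiles are exactly those containing a stable geodesic other than an edge. $\square$

### 4.2 Twisting is linear

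Let $f$ be an orientation preserving coarse conjugacy with relation $\mathcal R$. Suppose it carries an oriented edge over $c_1$ to an oriented edge over $c_2$. In the coordinates of §2.3, it induces increasing homeomorphisms $f_l,f_r\colon\mathbb R\to\mathbb R$ of the left and right arcs. They are quasi-isometries by (U2).

**Lemma 4.2.** *The difference $f_l-f_r$ is bounded, and there is $\lambda>0$ with*
$$|\tau_{c_2}(h_2)-\lambda\tau_{c_1}(h_1)|\le C\qquad\text{for all }(h_1,h_2)\in\mathcal R .$$
*If $\tau_{c_1}$ vanishes on $H_1$, then $\tau_{c_2}$ vanishes on $H_2$ and $\lambda$ is arbitrary. Otherwise $\lambda=\lim_{x\to\infty}f_l(x)/x$. In that case $C$, and a bound for $|\log\lambda|$, depend only on the groups and the constants of the uniform family.*

*Proof.* Choose lifts $\tilde h_i$ fixing the two edges. The point $x$ of the left arc and the point $x+\tau_{c_1}(h_1)$ of the right arc are carried by $\tilde h_1^{-1}$ to points with nearby coordinates. Applying (U2) to $\tilde h_2^{-1}f\tilde h_1$ gives
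$$f_r(x+\tau_{c_1}(h_1))-f_l(x)=\tau_{c_2}(h_2)+O(1),$$
uniformly in $x$ and $(h_1,h_2)$. The pair $(1,1)$ shows that $f_l-f_r$ is bounded.

If $\tau_{c_1}$ vanishes, then $\tau_{c_2}$ is bounded and homogeneous, so it vanishes too. Otherwise the values of $\tau_{c_1}$ include a subgroup $t\mathbb Z$ with $t\neq0$. The displayed formula shows that $f_l-f_l(0)$ is a quasimorphism on $t\mathbb Z$. As $f_l$ is an increasing quasi-isometry, $f_l(x)=f_l(0)+\lambda x+O(1)$ with $\lambda>0$. Substituting this in the formula finishes the proof. $\square$

## 5. Rigidity of active tiles

Let $P$ be an active tile over a piece $Y$, and let $\Gamma_P$ be its stabilizer in $\Gamma_H$. Define $\Delta_P$ to be the set of cyclic order preserving homeomorphisms $\delta$ of $\partial P$ for which
$$\{\gamma^{-1}\delta^k\gamma:\gamma\in\Gamma_P,\ k\in\mathbb Z\}$$
is a uniform family on $\partial P$.

**Proposition 5.1.** *The set $\Delta_P$ is a group containing $N_P$ with finite index, and the stabilizer in $\Delta_P$ of each edge of $P$ is infinite cyclic. Every coarse conjugacy $f$ conjugates $\Delta_P$ onto $\Delta_{f(P)}$.*

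When $Y=S$ this is implicit in [FM02] and [Mo03]. The discreteness argument below is close to [CSW11, Theorem 3.1].

We need one rigidity statement for the fundamental group $M$ of the mapping torus of a pseudo-Anosov class on $Y$:

> Every fiber respecting quasi-isometry $M\to M$ is at bounded distance from an isomorphism between finite index subgroups.

For closed $Y$ this follows from [FM02, Proposition 6.4]. If $Y$ has boundary, $M$ is a nonuniform lattice in $\mathrm{Isom}(\mathbb H^3)$ by Thurston's hyperbolization theorem. Schwartz [Sc95] proved the statement for all quasi-isometries of such lattices.

*Proof of Proposition 5.1.* Let $(h_1,h_2)\in\mathcal R$, and choose lifts stabilizing $P$ and $f(P)$. Then
$$\tilde h_2^{-1}(f\delta^kf^{-1})\tilde h_2=(\tilde h_2^{-1}f\tilde h_1)(\tilde h_1^{-1}\delta^k\tilde h_1)(\tilde h_2^{-1}f\tilde h_1)^{-1}.$$
This gives the last assertion.

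Let $V$ be the group of cyclic order preserving homeomorphisms $\delta$ of $\partial P$ for which $\{\gamma^{-1}\delta\gamma:\gamma\in\Gamma_P\}$ is uniform. It contains $N_P$ and $\Delta_P$.

Fix $g\in\Gamma_P$ that is pseudo-Anosov on $Y$, and put $M=N_P\rtimes\langle g\rangle$. Regard $Y$ as a punctured surface, and lift the singular flat structure of $g$ to its universal cover. Let $I$ be the group of orientation preserving isometries of this structure that preserve both foliations. It is a closed subgroup of the conformal group $\mathrm{PSL}_2(\mathbb R)$. It is proper, since it preserves a nonzero quadratic differential, and it contains the lattice $N_P$. Therefore $I$ is a lattice containing $N_P$ with finite index. In particular it acts on $\partial P$, and its edge stabilizers are its cusp groups.

Let $\delta\in V$. By Lemma 2.1, $\delta$ is induced by a quasi-isometry of $M$ lying over the identity of $\mathbb Z$. This is close to an isomorphism $\theta$ between finite index subgroups. Homomorphisms to $\mathbb Z$ at bounded distance are equal, so $\theta$ commutes with the projection to $\mathbb Z$.

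Hence $\theta$ restricts to an isomorphism between finite index subgroups of $N_P$, with boundary map $\delta$. Since $\delta$ preserves the cyclic order, this isomorphism is induced by an orientation preserving homeomorphism between two finite covers of $Y$. Up to isotopy, the homeomorphism conjugates a lift of some power $g^k$ to a lift of the same power.

By uniqueness of pseudo-Anosov representatives [FLP, Exposé 12], we may take the homeomorphism to be affine and to preserve both foliations. The two covers have the same Euler characteristic and hence the same area. So $\delta$ multiplies the two transverse measures by $\kappa$ and $1/\kappa$ for some $\kappa>0$, and it normalizes $I$.

If $\delta\in\Delta_P$, then by (U4) some positive power of $\delta$ lies in $N_P$. Thus $\kappa=1$ and $\delta\in I$. Conversely, the group $I\cap V$ is a finite union of cosets of $N_P$, so all its conjugates by elements of $\Gamma_P$ form one uniform family. Therefore $\Delta_P=I\cap V$. $\square$

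## 6. A common loose cover

**Proposition 6.1.** *Coarsely conjugate groups are loosely commensurable.*

Let $f$ be a coarse conjugacy from $H_1$ to $H_2$ with relation $\mathcal R$. Orient $S_2$ so that $f$ preserves orientation. If one group is finite, so is the other, and there is nothing to prove. We assume both are infinite.

### 6.1 Types and degrees

Use $f$ to identify the two circles, each keeping its own hyperbolic structure. By Propositions 4.1 and 5.1, the two groups then have the same edges, tiles and groups $\Delta_P$. Put $N_i=\pi_1S_i$, and let $U=\langle N_1,N_2\rangle\le\mathrm{Homeo}(S^1)$.

Every $u\in U$ is a coarse conjugacy from $H_1$ to $H_2$ with the same relation $\mathcal R$, although the constants depend on $u$. This is clear for $u\in N_1\cup N_2$. It passes to products because
$$\tilde h_2^{-1}uu'\tilde h_1=(\tilde h_2^{-1}u\tilde h_1)(\tilde h_2^{-1}\tilde h_1)^{-1}(\tilde h_2^{-1}u'\tilde h_1).$$
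So $U$ permutes the edges, the tiles, and the groups $\Delta_P$. Call the $U$-orbit of a tile or oriented edge its *type*. Pieces and oriented curves of $S_i$ inherit types, and every type occurs in both surfaces.

Let $e$ be an oriented edge facing an active tile $P$. Let $\delta_e$ be the positive generator of its stabilizer in $\Delta_P$. The positive generator of its stabilizer in $N_i$ acts on $\partial P$ as $\delta_e^{m_i(e)}$, for some integer $m_i(e)\ge1$.

If $u\in U$ carries such an edge $e_1$ to $e_2$, it conjugates $\delta_{e_1}$ to $\delta_{e_2}$. Following an orbit of $\delta_{e_1}$ gives
$$u_l(x)=\frac{m_1(e_1)}{m_2(e_2)}\,x+O(1). \tag{6.1}$$

Suppose that $e$ and $\bar e$ both face active tiles. Take $u=1$ in (6.1) and use the boundedness of $u_l-u_r$ from Lemma 4.2. We find that the ratio $m_i(e)/m_i(\bar e)$ does not depend on $i$. It is therefore invariant under both $N_1$ and $N_2$, and depends only on the type of $e$.

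Consequently there is a positive integer valued function $D$ on oriented edges facing active tiles, depending only on the type, such that
$$\frac{D(e)}{m_i(e)}=\frac{D(\bar e)}{m_i(\bar e)}\qquad(i=1,2)$$
whenever both sides are defined. We are free to replace $D$ by a multiple. For an oriented curve $c$ of $S_i$ with lift $e$, put $d(c)=D(e)/m_i(e)$.

Choose one active tile $P$ of each type, and let $U_P$ be its stabilizer in $U$.

**Lemma 6.2.** *After replacing $D$ by a multiple, each chosen $P$ has a finite index subgroup $\hat N_P\le\Delta_P$, normalized by $U_P$, such that:*

1. *$u\hat N_Pu^{-1}\le (N_i)_{uP}$ for all $u\in U$ and $i=1,2$;*
2. *the stabilizer in $\hat N_P$ of each edge $e$ facing $P$ is generated by $\delta_e^{D(e)}$.*

*Proof.* The subgroups $u^{-1}(N_i)_{uP}\,u$ have bounded index in $\Delta_P$. So they all contain a characteristic subgroup $\Delta'$ of finite index. If $P$ has no edges, take $\hat N_P=\Delta'$.

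Otherwise, let $\delta_e^{k(e)}$ generate the stabilizer of $e$ in $\Delta'$. Multiply $D$ so that every $D(e)/k(e)$ is an integer at least 4. The quotient of $\Delta'$ by all the elements $\delta_e^{D(e)}$ is a cocompact Fuchsian group, in which $\delta_e^{k(e)}$ has order exactly $D(e)/k(e)$. The group $U_P$ acts on this quotient by automorphisms. Let $\hat N_P$ be the preimage of a torsion free characteristic subgroup of finite index. $\square$

Let $\hat Y_P$ be the compact oriented surface with fundamental group $\hat N_P$. Suppose $u\in U$ carries $P$ to a tile over a piece $Y\subset S_i$. Conjugation by $u$ is then realized by an orientation preserving covering $\hat Y_P\to Y$, of degree $d(Y)=\chi(\hat Y_P)/\chi(Y)$. Every boundary component that it maps to the oriented curve $c$ is mapped with degree $d(c)$.

### 6.2 Gluing

Let $\Pi$ be the finite group of permutations of the boundary components of $\hat Y_P$ induced by $U_P$. Its orbits correspond to the types $\epsilon$ of oriented edges facing $P$. Let $n_\epsilon$ be the size of the orbit of type $\epsilon$.

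For each piece $Y\subset S_i$ of the same type as $P$, choose $u_Y\in U$ carrying $P$ to a tile over $Y$. For each $\pi\in\Pi$, choose $u_\pi\in U_P$ inducing it. Call the products $u_Yu_\pi$ the *charts* for $S_i$, and give $u_Yu_\pi$ the weight $1/(d(Y)|\Pi|)$.

Fix a boundary component $b$ of type $\epsilon$, and an oriented curve $c$ of type $\epsilon$ facing $Y$. The covering defined by $u_Y$ maps $d(Y)/d(c)$ boundary components to $c$. Hence the charts that map $b$ to $c$ have total weight
$$\frac1{d(Y)|\Pi|}\cdot\frac{d(Y)}{d(c)}\cdot\frac{|\Pi|}{n_\epsilon}=\frac1{n_\epsilon d(c)} .$$
Let $w_P$ be the total weight of the charts for $S_1$. Summing over $c$ gives $w_P=s(\epsilon)/n_\epsilon$, where $s(\epsilon)$ is the sum of $1/d(c)$ over the oriented curves of $S_1$ of type $\epsilon$.

Take one copy of $\hat Y_P$ for each pair consisting of a chart for $S_1$ and a chart for $S_2$. Weight the copy by the product of the two weights, divided by $w_P$. Label each of its boundary components by the pair $(c_1,c_2)$ of its images.

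For any oriented curves $c_1,c_2$ of type $\epsilon$, the boundary components labeled $(c_1,c_2)$ have total weight
$$n_\epsilon\cdot\frac1{n_\epsilon d(c_1)}\cdot\frac1{n_\epsilon d(c_2)}\cdot\frac1{w_P}=\frac1{d(c_1)\,d(c_2)\,s(\epsilon)} .$$
This is positive. If the reversed curves also face active pieces, it is unchanged by reversal, because $d(c)=d(\bar c)$.

Do this for all active types, clear denominators, and take each surface with its resulting integer multiplicity. We now assemble $\hat S$.

- If the $c_i$ have active pieces on both sides, pair the boundary components labeled $(c_1,c_2)$ with those labeled $(\bar c_1,\bar c_2)$, and join each pair by an annulus. The degrees at its two ends agree, so both coverings extend over it.
- To each remaining boundary component, attach an annulus covering the annuli about the two curves of its label.
- For each pair $(c_1,c_2)$ of oriented free curves of the same type, taken up to simultaneous reversal, add a separate annulus covering the annuli about $c_1$ and $c_2$. Call these the *free annuli*. Their degrees will be chosen in §6.3.

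Each boundary circle of the resulting surface has a label $(c_1,c_2)$, where the $c_i$ have the same type and face inert pieces $Z_i$. Every such label occurs. For each pair $(Z_1,Z_2)$ that arises, cap off all the corresponding circles by one connected surface of positive genus.

The pieces $Z_1$ and $Z_2$ have the same type, so the same types of oriented curves face them. Thus the boundary of the cap maps onto both $\partial Z_1$ and $\partial Z_2$.

Let $\hat S$ be a component of the closed surface obtained, and let $\hat A$ be the complement of its caps. Since $S_i$ is connected, $\hat A$ maps onto the support of $H_i$. So $\hat S$ is a loose cover of both $(S_1,H_1)$ and $(S_2,H_2)$.

### 6.3 Comparing the lifts

Let $\mathcal F$ be the set of free annuli in $\hat S$, and let $A'$ be the rest of $\hat A$. After passing to finite index, lifting gives homomorphisms $r_i\colon H_i\to\mathrm{Mod}(A',\partial A')$. Define $t_i\colon H_i\to\mathbb Z^{\mathcal F}$ by recording, for each free annulus, the twisting about its image in $S_i$.

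Let $(h_1,h_2)$ range over $\mathcal R$. Consider a copy of $\hat Y_P$ with charts $u_1,u_2$. For suitable lifts $\tilde h_i$, the class $r_2(h_2)^{-1}r_1(h_1)$ acts on $\partial P$ as
$$u_2^{-1}\,(\tilde h_2^{-1}u_2u_1^{-1}\tilde h_1)\,u_1 .$$
These maps form a uniform family. By (U4), they represent finitely many mapping classes of $\hat Y_P$.

Next consider an annulus of $\hat S$ labeled $(c_1,c_2)$. Some $u\in U$ carries an edge over $c_1$ to an edge over $c_2$. Lemma 4.2 gives $\tau_{c_2}(h_2)=\lambda\tau_{c_1}(h_1)+O(1)$.

If the annulus lies in $A'$, orient the curves to face active pieces. By (6.1) we may take $\lambda=d(c_2)/d(c_1)$. So the twistings $\tau_{c_i}(h_i)/d(c_i)$ of the two lifts differ boundedly.

Using Lemma 2.3, we conclude that
$$r_2(h_2)^{-1}r_1(h_1)\text{ lies in a finite set},\qquad t_2(h_2)-Et_1(h_1)\text{ is bounded}, \tag{6.2}$$
where $E$ is a diagonal matrix with positive real entries. In particular $r_1(H_1)$ and $r_2(H_2)$ are commensurable. Pass to finite index so that they are equal.

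It remains to make $E$ rational. Let $W_i\subset\mathbb R^{\mathcal F}$ be the span of $t_i(\ker r_i)$, a rational subspace. Suppose $r_1(a_1)=r_2(a_2)$. Apply (6.2) to $h_1=a_1^k$ and a related element $h_2$. The element $r_2(h_2^{-1}a_2^k)$ lies in a finite set, so $t_2(h_2)$ is within bounded distance of $kt_2(a_2)+W_2$. Dividing by $k$ and letting $k\to\infty$ gives
$$Et_1(a_1)-t_2(a_2)\in W_2\qquad\text{whenever }r_1(a_1)=r_2(a_2). \tag{6.3}$$
Taking $a_2=1$ shows that $EW_1\subset W_2$. By symmetry, $\dim W_1=\dim W_2$.

The conditions (6.3) are affine equations with rational coefficients in the entries of $E$. They have a positive real solution, so they have a positive rational solution $E'$. It satisfies $E'W_1=W_2$.

Choose the degrees of the free annuli over $S_1$ and $S_2$, written as diagonal matrices $d_1$ and $d_2$, so that $d_2=E'd_1$. The lift $\hat H_i$ is then commensurable with
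$$\{(r_i(h),\,d_i^{-1}t_i(h)):h\in H_i\}\le\mathrm{Mod}(A',\partial A')\times\mathbb Q^{\mathcal F}.$$
The group $t_i(\ker r_i)$ is a lattice in $W_i$. So (6.3) for $E'$ shows that each element of one of these two groups differs from an element of the other by a bounded vector in $\mathbb Q^{\mathcal F}$. The denominators are bounded, so only finitely many such vectors occur. The two groups are therefore commensurable. This proves Proposition 6.1. $\square$

## 7. The endgame: classification and rigidity

### 7.1 Proofs of Theorems 1.3 and 1.1

A fiber respecting quasi-isometry $\Gamma_{H_1}\to\Gamma_{H_2}$ gives a coarse conjugacy, and Proposition 6.1 applies. Conversely, let $\hat H$ be the intersection of two commensurable lifts. By Proposition 3.2 and Lemma 2.1, there is a fiber respecting quasi-isometry from $\Gamma_{\hat H}$ to each $\Gamma_{H_i}$. This proves Theorem 1.3.

For Theorem 1.1 we need one algebraic fact.

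**Lemma 7.1.** *Let $\rho_i\colon F_i\to H$, $i=1,2$, be noninjective surjections from free groups of finite rank at least 2. There is an isomorphism $\theta$ between finite index subgroups of $F_1$ and $F_2$ with $\rho_2\theta=\rho_1$.*

*Proof.* By Marshall Hall's theorem, a nontrivial $k_i\in\ker\rho_i$ belongs to a basis of a finite index subgroup of $F_i$. Shrink these two subgroups to the preimages of the intersection of their images. We may then assume that $F_i=B_i*\langle k_i\rangle$, with $B_i$ of rank $b_i\geq1$ and $\rho_1(B_1)=\rho_2(B_2)$.

The kernel of the map $F_i\to\mathbb Z/n_i$ that kills $B_i$ and sends $k_i$ to 1 has rank $n_ib_i+1$. It has a basis consisting of a basis of $B_i$, the element $k_i^{n_i}$, and the elements $x^{-1}k_i^jxk_i^{-j}$, for $x$ in the basis of $B_i$ and $0<j<n_i$. All but the first $b_i$ of these lie in $\ker\rho_i$.

Choose $n_1b_1=n_2b_2\ge b_1+b_2$. In the first subgroup, multiply $b_2$ of the kernel generators by words in $B_1$, so that they have the same images as the basis of $B_2$. Then multiply the basis elements of $B_1$ by words in these new generators, so that they map trivially. The two subgroups now have bases with the same list of images. $\square$

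*Proof of Theorem 1.1.* By Theorem 2.2, a quasi-isometry $\Gamma_1\to\Gamma_2$ induces a pair $(f,\phi)$ as in Lemma 2.1. Proposition 6.1 gives condition (2). If $\rho_1$ has infinite kernel, then the lifts of $\rho_2(\phi(\ker\rho_1))$ form a uniform family. By (U4), $\rho_2$ takes finitely many values on the infinite set $\phi(\ker\rho_1)$, so it is unfaithful. By symmetry this gives (1).

Conversely, let $\hat H$ be the intersection of the two lifts. A finite index subgroup of $F_i$ surjects onto $\hat H$. This surjection defines a surface-by-free group $\hat\Gamma_i$ with fiber $\hat S$. By Proposition 3.2 and Lemma 2.1, $\hat\Gamma_i$ is quasi-isometric to $\Gamma_i$. The groups $\hat\Gamma_1$ and $\hat\Gamma_2$ are isomorphic in the faithful case, and commensurable by Lemma 7.1 in the unfaithful case.

If one monodromy group has full support, so does the other. The loose covers are then finite covers, and $\hat\Gamma_i$ has finite index in $\Gamma_i$. $\square$

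### 7.2 Proof of Theorem 1.2(1)

Let $G$ be a finitely generated group quasi-isometric to $\Gamma$, and suppose $H$ is infinite. The group $G$ quasi-acts properly and coboundedly on $\Gamma$. By Theorem 2.2 and Lemma 2.1, it acts on $S^1$ by coarse conjugacies of $H$. Let $\bar G\le\mathrm{Homeo}(S^1)$ be its image. There are maps $\phi_g\colon H\to H$, for $g\in\bar G$, such that
$$\{\widetilde{\phi_g(h)}{}^{-1}g\,\tilde h:g\in\bar G,\ h\in H\}\quad\text{is uniform.} \tag{7.1}$$

The group $G$ also quasi-acts coboundedly on the Cayley tree of $F$. By Mosher, Sageev and Whyte [MSW03, Theorem 1], a cobounded quasi-action on a bushy tree of bounded valence is quasiconjugate to an isometric action on another such tree $X$.

A vertex stabilizer $G_x$ is at finite Hausdorff distance from a fiber. So it acts on $S^1$ by a uniform family, properly and cocompactly on triples. By the convergence group theorem [Ga92], [CJ94], $G_x$ is virtually a closed surface group, and it acts on $S^1$ with finite kernel. Let $L\le\bar G$ be the image of an orientation preserving surface subgroup of finite index in $G_x$.

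**Claim.** *$\bar G$ has a normal subgroup commensurable with $L$.*

Suppose first that $\mathcal C$ is empty. Then $\mathbb H^2$ is a single active tile, and $\bar G$ normalizes the group $\Delta$ of Proposition 5.1. By (U4), $L\cap\Delta$ has finite index in $L$. Being cocompact on triples, it also has finite index in $\Delta$. So $\bar G\cap\Delta$ is the required subgroup.

Now suppose that $\mathcal C$ is nonempty. By Proposition 4.1, $\bar G$ permutes the edges.

**Step 1: Every uniform subset of $\bar G$ lies in finitely many cosets of $L$.** Since $L$ is cocompact on triples, it suffices to show that a precompact subset of $\bar G$ is finite.

Let $t$ be a triple of endpoints of edges, let $n_1,\dots,n_p$ generate $N$, and put $Z=t\cup n_1t\cup\dots\cup n_pt$. The edges are locally finite, so a precompact subset of $\bar G$ has finitely many restrictions to $Z$. It remains to show that an element $g\in\bar G$ fixing $Z$ pointwise is trivial.

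By (7.1) there are $\gamma_k\in\Gamma_H$ such that $\{\gamma_k^{-1}g^k:k\in\mathbb Z\}$ is precompact. The triples $\gamma_k^{-1}t$ and $(\gamma_k^{-1}n_j\gamma_k)\gamma_k^{-1}t$ then lie in a compact set. So there are finitely many possibilities for each $\gamma_k^{-1}n_j\gamma_k$, and hence for $\gamma_k$. Thus the powers of $g$ form a precompact family. A circle homeomorphism with three fixed points and equicontinuous powers is the identity.

**Step 2: A finite index subgroup of $L$ preserves the twistings.** For $s\in L$ we may take $\phi_s(1)=1$. By Lemma 4.2, each $\tau_c\circ\phi_s$ is uniformly close to a function $\lambda\tau_{c'}$, with $|\log\lambda|$ uniformly bounded.

Homogeneous functions at bounded distance are equal. Also $\phi_{ss'}$ and $\phi_s\phi_{s'}$ differ by right multiplication by elements of a finite set, by (U4). We therefore get an action of $L$ on the set of positive multiples of the nonzero twistings.

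A finite index subgroup $L_1$ preserves each of the finitely many rays in this set. It scales each ray by a bounded homomorphism to $\mathbb R_{>0}$, which must be trivial. So $\tau_c\circ\phi_s-\tau_c$ is uniformly bounded for $s\in L_1$ and $c\in\mathcal C$.

**Step 3: The orbits of $L_1$ on $\bar G/L$ have bounded size.** Fix tiles $P_1,\dots,P_m$, one over each active piece. For each $s\in L_1$ and each $j$, choose $n\in N$ so that $sn$ carries some $P_{j'}$ to $P_j$. By Proposition 5.1 and (U4), the restrictions of the maps $sn$ to $\partial P_{j'}$ lie in finitely many cosets of $N_{P_j}$. These data partition $L_1$ into finitely many classes.

Let $s,s'$ lie in the same class, and let $h\in H$. By (7.1), suitable lifts of $\phi_s(h)^{-1}\phi_{s'}(h)$ restrict to a uniform family on each $\partial P_j$. By Step 2, the twistings of these classes are bounded. So by (U4) and Lemma 2.3, they lie in a finite set independent of $s,s',h$.

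By (7.1), the maps $\tilde h^{-1}s^{-1}s'\tilde h$ therefore form a uniform family. Every $g\in\bar G$ is some $\tilde h$ times a member of a fixed uniform family. Hence the maps $g^{-1}s^{-1}s'g$ also form a uniform family. By Step 1, as $s'$ ranges over a class, the coset $s'gL$ takes a number of values bounded independently of $g$. This proves Step 3.

Since $L_1$ is finitely generated, it has finitely many subgroups of any given index. So a finite index subgroup of $L_1$ acts trivially on $\bar G/L$. The kernel of the action of $\bar G$ on $\bar G/L$ is then the subgroup required by the Claim.

We finish by lifting this normal subgroup, $\bar N$ say, to $G$. There are finitely many orbits of edges in $X$, and all vertex and edge stabilizers are commensurable. Replace $\bar N$ by a characteristic subgroup of finite index. We may then assume that $\bar N$ is a closed oriented surface group, and that its inclusion in $\bar G$ lifts to a homomorphism into each edge stabilizer.

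Let $b$ bound the orders of the kernels of the actions of vertex stabilizers on $S^1$. Two lifts into one vertex stabilizer agree on a subgroup of index at most $b$. Since $X$ is connected, all the lifts agree on the intersection of the subgroups of $\bar N$ of index at most $b$.

The common image $N_0$ of this intersection is normal in $G$, because a conjugate of a lift is a lift. It fixes $X$ pointwise and has finite index in every vertex stabilizer. So $G/N_0$ acts properly and cocompactly on the bushy tree $X$, and has a noncyclic free subgroup of finite index. The preimage of that subgroup in $G$ is surface-by-free. $\square$

### 7.3 Proof of Theorem 1.2(2)

If $H$ has full support, combine part (1) with Theorem 1.1. The case of finite $H$ was discussed in the introduction. Suppose then that $H$ is infinite and has an inert piece. We find infinitely many commensurability classes of groups quasi-isometric to $\Gamma$, using invariants like those of [CSW11].

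By Theorem 2.2, a commensuration between surface-by-free groups matches the fiber subgroups. It therefore gives a common finite cover of the fibers, in which the monodromy groups have commensurable lifts. By Proposition 4.1, the two reduction systems have the same preimage there.

In particular, $\chi(A)/\chi(S)$ is a commensurability invariant. Adding handles to an inert piece gives a loose cover, and hence a quasi-isometric group. If $\chi(A)\ne0$, this produces infinitely many values of the invariant.

If $\chi(A)=0$, all pieces are inert. For a piece $Z$, define
$$\nu_Z(h)=\frac1{|\chi(Z)|}\sum_{c\subset\partial Z}\frac1{|\tau_c(h)|}$$
on the set of $h\in H$ whose twistings are all nonzero. This function is homogeneous of degree $-1$. It is unchanged when $Z$ is replaced by a component of its preimage in a finite cover. So the number of distinct functions $\nu_Z$ is a commensurability invariant.

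Now build a loose cover with $n$ pieces over each piece of $S$. For each curve of $\mathcal C$, join every piece over one side to every piece over the other by an annulus of degree one. Give the $j$th piece over $Z$ genus $j$. This cover has at least $n$ distinct functions $\nu$, and $n$ is arbitrary. $\square$

## 8. Closing remarks

### 8.1 The quasi-isometry group

The equality of the quasi-isometry group with the commensurator has an exact range, smaller than that of Theorem 1.2.

**Proposition 8.1.** *For a surface-by-free group $\Gamma$, the natural map $\mathrm{Comm}(\Gamma)\to\mathrm{QI}(\Gamma)$ is an isomorphism if and only if the monodromy is faithful and irreducible. In all other cases $\mathrm{QI}(\Gamma)$ is uncountable.*

*Proof.* In the faithful irreducible case, surjectivity follows from Theorem 2.2 and [Mo03]. Injectivity holds for all finitely generated groups [FM02, §7.4]. Since $\mathrm{Comm}(\Gamma)$ is countable, it remains to prove the last sentence.

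Suppose $\mathcal C$ is nonempty. Represent $H$ by homeomorphisms that are linear shears on the annuli about $\mathcal C$. For any set $\mathcal E$ of edges, let $\Psi_{\mathcal E}$ be a homeomorphism of $\mathbb H^2$ that covers a linear Dehn twist on the strips about the edges in $\mathcal E$, and covers the identity elsewhere. Every conjugate $\tilde h^{-1}\Psi_{\mathcal E}\tilde h$ has the same form, so these conjugates are uniformly bilipschitz. By Lemma 2.1 we get uncountably many quasi-isometries, with distinct boundary maps on the fiber.

Suppose $\rho$ is unfaithful. As in Lemma 7.1, we may assume $F=B*\langle k\rangle$ with $\rho(k)=1$. Reversing any chosen set of $k$-lines in the Cayley tree gives a tree automorphism $\phi$ with $\rho\phi=\rho$. This yields uncountably many elements of $\mathrm{QI}(F)$. Each lifts to $\Gamma$ by Lemma 2.1, with $f$ the identity. $\square$

### 8.2 Other quotient groups

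Theorem 1.3 applies to all finitely generated subgroups of $\mathrm{Mod}(S)$. For cyclic subgroups, it extends the fiber respecting classification of pseudo-Anosov mapping tori in [FM02, §8.2] to all mapping tori.

It gives a full quasi-isometry classification whenever quasi-isometries are known to respect fibers. Margolis [Ma21] established this for quotients of type $F_3$ with infinitely many ends. We do not determine when it holds for general quotients. In particular, our results do not classify surface-by-surface groups up to quasi-isometry.

## References

- **[BN08]** J. Behrstock and W. Neumann, Quasi-isometric classification of graph manifold groups, *Duke Math. J.* 141 (2008).
- **[BN12]** J. Behrstock and W. Neumann, Quasi-isometric classification of non-geometric 3-manifold groups, *J. Reine Angew. Math.* 669 (2012).
- **[CB88]** A. Casson and S. Bleiler, *Automorphisms of surfaces after Nielsen and Thurston*, Cambridge University Press, 1988.
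- **[CJ94]** A. Casson and D. Jungreis, Convergence groups and Seifert fibered 3-manifolds, *Invent. Math.* 118 (1994).
- **[CM17]** C. Cashen and A. Martin, Quasi-isometries between groups with two-ended splittings, *Math. Proc. Cambridge Philos. Soc.* 162 (2017).
- **[CSW11]** D. Calegari, H. Sun and S. Wang, On fibered commensurability, *Pacific J. Math.* 250 (2011).
- **[DDLS24]** S. Dowdall, M. Durham, C. Leininger and A. Sisto, Extensions of Veech groups II: Hierarchical hyperbolicity and quasi-isometric rigidity, *Comment. Math. Helv.* 99 (2024).
- **[FLP]** A. Fathi, F. Laudenbach and V. Poénaru, *Travaux de Thurston sur les surfaces*, Astérisque 66–67 (1979).
- **[FM00]** B. Farb and L. Mosher, On the asymptotic geometry of abelian-by-cyclic groups, *Acta Math.* 184 (2000).
- **[FM02]** B. Farb and L. Mosher, The geometry of surface-by-free groups, *Geom. Funct. Anal.* 12 (2002). Numbering follows arXiv:math/0008215.
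- **[Ga92]** D. Gabai, Convergence groups are Fuchsian groups, *Ann. of Math.* 136 (1992).
- **[Iv92]** N. Ivanov, *Subgroups of Teichmüller modular groups*, Transl. Math. Monogr. 115, AMS, 1992.
- **[Le82]** F. T. Leighton, Finite common coverings of graphs, *J. Combin. Theory Ser. B* 33 (1982).
- **[Ma21]** A. Margolis, The geometry of groups containing almost normal subgroups, *Geom. Topol.* 25 (2021).
- **[Mo03]** L. Mosher, Fiber respecting quasi-isometries of surface group extensions, arXiv:math/0308067.
- **[MSW03]** L. Mosher, M. Sageev and K. Whyte, Quasi-actions on trees I. Bounded valence, *Ann. of Math.* 158 (2003).
- **[Pa96]** F. Paulin, Un groupe hyperbolique est déterminé par son bord, *J. London Math. Soc.* 54 (1996).
- **[Sc95]** R. Schwartz, The quasi-isometry classification of rank one lattices, *Publ. Math. IHÉS* 82 (1995).
- **[SW22]** S. Shepherd and D. Woodhouse, Quasi-isometric rigidity for graphs of virtually free groups with two-ended edge groups, *J. Reine Angew. Math.* 782 (2022).
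- **[Wh10]** K. Whyte, Coarse bundles, arXiv:1006.3347.
- **[Wo21]** D. Woodhouse, Revisiting Leighton's theorem with the Haar measure, *Math. Proc. Cambridge Philos. Soc.* 170 (2021).
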